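\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\bk}{\mathbf k}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title{\bf Energy solutions of the KPZ equation:\\ uniqueness without stationarity or time reversal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the KPZ equation
$$\partial_th=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi\quad\text{on }(0,T)\times\R$$
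as a martingale problem, in which the square is the limit of the renormalized squares of $\partial_xh$ averaged at scale $\e$. A solution has order $\gamma\le 1/2$ if, up to arbitrarily small losses, this limit is attained at rate $\e^\gamma$ in the parabolic Sobolev space of index $-1-\gamma$. We prove that solutions of order $\gamma$ are unique if and only if $\gamma>1/8$. Above this threshold they are exactly the Cole--Hopf solutions, for general initial data including the narrow wedge. No stationarity, absolute continuity or time reversal is assumed. In particular, stationary energy solutions in the original sense of Gon\c calves and Jara are unique, and they have the martingale representation property. At order $1/8$ we construct a second adapted solution, which agrees with the stationary one outside a compact set.
\end{abstract}

\noindent{\footnotesize{\bf 2020 Mathematics Subject Classification}: 60H15, 60H17, 35R60}

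\noindent{\footnotesize{\bf Keywords}: KPZ equation, stochastic Burgers equation, energy solutions, Kolmogorov equations with singular drift, martingale representation, convex integration}

\section{Introduction}

Let $\xi$ be a space-time white noise. The subject of this paper is the KPZ equation
\begin{equation}\label{kpz}
\partial_th=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi\quad\text{on }(0,T)\times\R .
\end{equation}
Its solutions look like Brownian motions in $x$, so the square has to be defined by a limit. In this introduction we take $\nabla_\e h(x)=(h(x+\e)-h(x))/\e$; more general averages are allowed later. The most direct reading of \eqref{kpz} is that $h$ is adapted and that
\begin{equation}\label{err}
E_\e[h]:=\partial_th-\tfrac12\partial_x^2h-\tfrac12\big((\nabla_\e h)^2-\e^{-1}\big)+\tfrac1{24}-\xi
\end{equation}
tends to zero in the sense of distributions. The constant $1/24$ only fixes the vertical speed.

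Several notions of solution are in use. The Cole--Hopf solution is the logarithm of a solution of $\partial_tZ=\frac12\partial_x^2Z+Z\xi$, see \cite{BG}. The pathwise theories \cite{H1,H2,GIP,PR} give existence and uniqueness among functions with a prescribed local expansion in terms of the noise. Gon\c calves and Jara \cite{GJ} introduced a third notion, which asks neither for a transform nor for an expansion. Their \emph{stationary energy solutions} solve the martingale problem, have white noise as the law of $\partial_xh$ at each time, and satisfy the energy estimate
\begin{equation}\label{gj}
\E\,\langle E_\e[h],1_{[s,t]}\otimes\varphi\rangle^2\le C\e\,(t-s)\|\varphi\|_{L^2}^2 .
\end{equation}
They showed that limit points of many weakly asymmetric particle systems have these properties, and left uniqueness open.

Gubinelli and Jara \cite{GuJ} strengthened the definition by requiring that the time reversed process also solves a martingale problem. Gubinelli and Perkowski \cite{GP1} proved uniqueness for this stronger notion. Later work covers laws with a density with respect to the stationary law \cite{GP2}, or replaces time reversal by a bound on the additive functionals of \emph{all} cylinder functions in the $H^{-1}$ norm of the invariant measure \cite{GP3,GPP}. Certain models out of equilibrium have been treated by comparison with the stationary case \cite{Y}. Uniqueness theorems for generators of other singular equations, such as \cite{N}, are also stated relative to an invariant measure. To our knowledge two questions have remained open. Are energy solutions in the original sense unique? And is there a martingale problem of this kind that is well posed far from equilibrium?

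We answer both. Say that $h$ is an \emph{energy solution of order} $\gamma\in(0,\frac12]$ if it is adapted, has the expected H\"older regularity, and $E_\e[h]$ is almost surely of size $\e^\gamma$ in the local parabolic Sobolev space of index $-1-\gamma$, up to arbitrarily small losses in the exponents (Definition \ref{energy}). Estimate \eqref{gj} gives order $1/2$. The results are as follows.
\begin{itemize}
\item For $\gamma>1/8$, $h$ is an energy solution of order $\gamma$ if and only if $e^h$ solves the stochastic heat equation (Theorem \ref{main}). The initial value problem is therefore well posed for general, even measure-valued, data (Theorem \ref{ivp}).
\item The stationary energy solutions of \cite{GJ} are unique, pathwise and in law (Theorem \ref{stat}).
\item At order $1/8$, and hence at every lower order, uniqueness fails, pathwise and in law (Theorem \ref{sharp}).
\end{itemize}
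We treat the scalar equation only, and we do not verify the energy condition for any particle system out of equilibrium.

The method resembles Zhu's treatment \cite{Z}, building on \cite{BPS}, of semilinear Kolmogorov equations whose drift obeys no sector condition. There the drift is kept inside the generator. A weak solution with a little extra regularity is shown, by one-sided averaging in time, to be a generalized solution, that is, a limit of strong solutions with vanishing errors \cite[Proposition 2.7]{Z}. It\^o's formula is applied to strong solutions only, and it survives the limit as an integral against the coordinate martingales \cite[Lemma 4.6, Theorem 4.7]{Z}.

To bring \eqref{kpz} into this form, we use the coordinate martingales of $h$ to drive a stationary Cole--Hopf solution $H$. The noise cancels in $w=h-H$, which is then a weak solution of the semilinear Kolmogorov equation
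\begin{equation}\label{kol}
\partial_tw=\tfrac12\partial_x^2w+\partial_xH\,\partial_xw+\tfrac12(\partial_xw)^2 .
\end{equation}
The theorems of \cite{Z} do not apply to it, since the drift $\partial_xH$ is a white noise. The main new step is to show that the rate in \eqref{err} forces $w$ to have almost $3/2$ derivatives in $L^2$. For pathwise solutions, regularity of this kind goes back to \cite{H1}. Once it is known, a commutator estimate of the type used in \cite{CET,GIP} shows that $w$ is a generalized solution.

The counterexample is a convex integration scheme in the spirit of \cite{DS}; see \cite{HZZ} for such schemes for singular stochastic equations. Ours cancels errors by resonance with the noise. For ordinary stochastic equations with distributional drift, Kremp and Perkowski \cite{KP} showed that mere convergence of the regularized drift need not determine the solution.

Section 2 proves the gain of regularity for a linear equation. Section 3 treats \eqref{kol} and identifies energy solutions. Section 4 deduces uniqueness and martingale representation, first for general initial data and then in the setting of \cite{GJ}. Section 5 contains examples, including the second solution of order $1/8$. Two elementary stochastic lemmas are proved in the Appendix.

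\section{The Linear Equation}

This section is deterministic. Put $O=(0,T)\times\R$, $\partial=\partial_x$ and $\cL=\partial_t-\frac12\partial^2$. A \emph{cutoff} is a function $\chi\in C_c^\infty(O)$. Fix a probability density $\rho$ on $\R$ of bounded variation, supported in a compact interval $I\ni0$. Set
$$\rho_\e=\e^{-1}\rho(\cdot/\e),\qquad J_\e f=\rho_\e*f,\qquad \nabla_\e=\partial J_\e ,$$
with convolution in $x$ only. The choice $\rho=1_{[-1,0]}$ gives the difference quotient.

Unless stated otherwise, $\e,\lambda,\mu$ belong to $\{2^{-n}:n\ge0\}$. We write $a_\e\la b_\e$ if $a_\e=O(\e^{-\kappa}b_\e)$ as $\e\to0$, for every $\kappa>0$. For functions on $O$ such bounds are meant uniformly on compact sets. For random quantities the constants may be random.

For $\bk=(\tau,k)\in\R^2$ let $\langle\bk\rangle=(1+|\tau|+k^2)^{1/2}$. We use the norms
$$\|f\|_s^2=\int\langle\bk\rangle^{2s}|\hat f(\bk)|^2d\bk,\qquad
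\|f\|_{(s)}^2=\int\|f(t,\cdot)\|_{H^s(\R)}^2dt .$$
Multiplication by a cutoff is bounded in each of them. Also $\|\cL f\|_{s-2}\le C\|f\|_s$, and $\|f\|_s\le\|f\|_{(s)}$ for $s\le0$. We write $w\in F^\beta$ if $\|\chi w\|_{(\beta)}<\infty$ for every cutoff. Local bounds are deduced from global ones by first multiplying all functions by a larger cutoff, usually without comment.

\begin{definition}\label{def}
(i) A function on $O$ is \emph{regular} if it is locally H\"older continuous with some exponent $\vartheta>0$ and, for each $\alpha<1/2$, it is $\alpha$-H\"older in $x$ uniformly on compact sets. For random fields, $\vartheta$ is taken nonrandom.

(ii) A family $(R_\e)$ of distributions on $O$ has \emph{order} $\gamma>0$ if $\|\chi R_\e\|_{-1-\gamma-\kappa}\la\e^\gamma$ for every cutoff $\chi$ and every $\kappa>0$.
\end{definition}

\subsection{Estimates for the Drift Term}

\begin{lemma}\label{prod}
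Let $0<\alpha<1/2$ and $0\le\beta<3/2$. Let $g,w$ be functions on $\R$ with $\|g\|_{C^\alpha}\le1$ and $\|w\|_{H^\beta}\le1$, and put $P_\e=\nabla_\e g\,\nabla_\e w$.

(i) $P_\e=P'_\e+P''_\e$, where $\|P_\e'\|_{H^{-1/2}}\le C\e^{\alpha-1/2}$ and $\|P''_\e\|_{L^2}\le C\e^{\alpha+\beta-2}$.

(ii) If $\beta\ge1$ and $\lambda<\e$, then
$\|J_\e P_\lambda-P_\e\|_{L^2}\le C(\lambda^{\alpha+\beta-2}+\e^{-1}\lambda^\alpha)$.
\end{lemma}

\begin{proof}
The operator $\nabla_\mu$ is convolution with a measure of mass zero and total variation $C/\mu$, supported in $\mu I$. Hence
$$\|J_\mu g-g\|_\infty\le C\mu^\alpha,\qquad\|\nabla_\mu g\|_\infty\le C\mu^{\alpha-1}.$$
If $\beta\le1$, then $\|\nabla_\e w\|_{L^2}\le C\e^{\beta-1}$, and (i) holds with $P'_\e=0$.

Let $\beta\ge1$. From $\|\partial w(\cdot+y)-\partial w\|_{L^2}\le C|y|^{\beta-1}$ we get
$$\|\nabla_\mu w-\partial w\|_{L^2}\le C\mu^{\beta-1},\qquad\|\partial\nabla_\mu w\|_{L^2}\le C\mu^{\beta-2}.$$
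Write $P_\mu-P_{2\mu}=\partial U_\mu+G_\mu$, where
$$U_\mu=(J_\mu g-J_{2\mu}g)\nabla_\mu w,\qquad
G_\mu=\nabla_{2\mu}g\,(\nabla_\mu w-\nabla_{2\mu}w)-(J_\mu g-J_{2\mu}g)\,\partial\nabla_\mu w .$$
The $L^2$ norms of $U_\mu$, $\partial U_\mu$ and $G_\mu$ are at most $C\mu^\alpha$, $C\mu^{\alpha-1}$ and $C\mu^{\alpha+\beta-2}$. By interpolation, $\|\partial U_\mu\|_{H^{-1/2}}\le C\mu^{\alpha-1/2}$. Summing over $\e\le\mu<1$ and adding $P_1$ to the second part proves (i).

For (ii), we sum over $\lambda\le\mu<\e$ and obtain
$$J_\e P_\lambda=J_\e P_\e+\nabla_\e\sum U_\mu+J_\e\sum G_\mu .$$
The last term is $O(\lambda^{\alpha+\beta-2})$ in $L^2$. Replacing $\nabla_\mu w$ by $\nabla_\e w$ in each $U_\mu$ costs $O(\e^{\alpha+\beta-2})$ in total. The first two terms then become
$$J_\e(\nabla_\e g\,\nabla_\e w)+\nabla_\e\big((J_\lambda g-J_\e g)\nabla_\e w\big).$$
Moving the factor $\nabla_\e w$ outside both convolutions costs $O(\e^{\alpha-1}\e^{\beta-1})$. What remains is $\nabla_\e w\,\nabla_\e J_\lambda g$, which differs from $P_\e$ by $O(\e^{-1}\lambda^\alpha)$.
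\end{proof}

\subsection{Regularity of Solutions}

We now consider $\cL w=\partial g\,\partial w$, in an approximate form that serves for both existence and uniqueness. Put $\osc_\e w(t,x)=\sup_{y\in I}|w(t,x-\e y)-w(t,x)|$. The conditions are the following.

\medskip
\noindent(A1) The functions $g$ and $w$ are regular.

\smallskip
\noindent(A2) Either $w^\e=w$ for all $\e$, or $w^\e$ are functions with $|w^\e-J_\e w|\la\e$.

\smallskip
\noindent(A3) $\cL w^\e=\nabla_\e g\,\nabla_\e w+S_\e+R_\e$, where $|S_\e|\la\e^{-1}\osc_\e w$ and $(R_\e)$ has order $\gamma\in(\frac18,\frac12]$.

\begin{proposition}\label{reg}
Under (A1)--(A3), $w\in F^\beta$ for every $\beta<3/2$.
\end{proposition}

\begin{proof}
Let $\beta^*=\sup\{\beta<3/2:w\in F^\beta\}$ and $\theta=3/2-\beta^*$. By (A1), $\beta^*\ge1/2$. Suppose that $\theta>0$.

For $1/2<\beta\le1$, the Sobolev embedding on intervals of length $\e|I|$, integrated over their position, gives $\|\osc_\e v\|_{L^2(\R)}\le C\e^\beta\|v\|_{H^\beta}$. Using this if $\beta^*>1/2$, and (A1) otherwise, we find
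$$\|\chi S_\e\|_0\la\e^{\min(\beta^*,1)-1}\le\e^{-\theta}.$$

Let $\Delta_\lambda$ be the projection onto the spatial frequencies $1/(2\lambda)<|k|\le1/\lambda$. On this band $|i\tau+k^2/2|\ge c\langle\bk\rangle^2$. Consequently, if $v$ has compact support and $\cL v=\sum_if_i$, then
\begin{equation}\label{heat}
\|\Delta_\lambda v\|_0\le C\sum_i\lambda^{2-s_i}\|f_i\|_{-s_i}\qquad\text{for any }s_i\le2 .
\end{equation}
Let $\bar w=w$ in the first case of (A2), and $\bar w=J_\e w$ in the second. We have
$$\cL(\chi\bar w)=\chi\cL w^\e+\chi\cL(\bar w-w^\e)+(\partial_t\chi+\tfrac12\partial^2\chi)\bar w-\partial(\bar w\,\partial\chi).$$
The last two terms are bounded in $\|\cdot\|_{-1/2-\kappa}$, and the second is $\la\e$ in $\|\cdot\|_{-2}$. To the first we apply (A3) and Lemma \ref{prod}(i), with $\alpha$ close to $1/2$ and $\beta$ close to $\beta^*$. Finally, $\|\chi(w-\bar w)\|_{(\beta-1)}\le C\e$ for $\beta<\beta^*$. Thus \eqref{heat} yields, for $\e\le\lambda$,
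\begin{equation}\label{boot}
\|\Delta_\lambda(\chi w)\|_0\la\lambda^{3/2}+\lambda^2\e^{-\theta}+\lambda^{1-\gamma}\e^\gamma+\e\lambda^{1/2-\theta}.
\end{equation}

We are free to choose $\e$. Take it within a factor $2$ of $\lambda^{1+a}$, with $a>0$. The four exponents of $\lambda$ in \eqref{boot} then exceed $\beta^*$ by
$$\theta,\qquad\tfrac12-a\theta,\qquad a\gamma+\theta-\tfrac12,\qquad a .$$
They can all be made positive provided that $\gamma>\theta(1-2\theta)$. This holds because $\theta(1-2\theta)\le1/8$. The choice of $a$ does not depend on $\chi$. So $w\in F^\beta$ for some $\beta>\beta^*$, a contradiction.
\end{proof}

\section{The Non-linear Equation}

\subsection{Weak Solutions are Generalized Solutions}

Fix a nonnegative $\eta\in C_c^\infty((0,1)\times(-1,1))$ of integral one, and put
$$\eta^\delta(t,x)=\delta^{-3}\eta(t/\delta^2,x/\delta).$$
Space-time convolution with $\eta^\delta$ uses only the past. The next statement is still deterministic. It says that a weak solution of \eqref{kol} is a limit of smooth solutions whose errors vanish in every space of negative index.

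\begin{proposition}\label{gen}
Let $H$ and $w$ be regular with exponent $\vartheta\le 1$, and put
$$P_\e=\nabla_\e H\,\nabla_\e w+\tfrac12(\nabla_\e w)^2 .$$
Assume that $R_\e=\cL w-P_\e$ has order $\gamma\in(\frac18,\frac12]$. Fix an integer $K\ge3/\vartheta$, and set $\delta=\e^K$ and $v_\e=\eta^\delta*J_\e w$. Then
$$r_\e:=\cL v_\e-\nabla_\e H\,\partial v_\e-\tfrac12(\partial v_\e)^2$$
satisfies $\|\chi r_\e\|_{-s}\to0$ for every cutoff $\chi$ and every $s>0$. Moreover,
$$\|\chi\partial v_\e\|_0=O(1),\qquad\|\chi\partial^2v_\e\|_0\la\e^{-1/2}.$$
\end{proposition}

\begin{proof}
On any compact set, $v_\e$ is defined for small $\e$. Proposition \ref{reg} applies with $g=H+w/2$, $w^\e=w$ and $S_\e=0$. So $w\in F^\beta$ for all $\beta<3/2$, which gives the last two bounds.

The functions $\nabla_\e H$ and $\nabla_\e w$ are $O(\e^{-1})$, and over distances of order $\delta$ they vary by $O(\e^{-1}\delta^\vartheta)=O(\e^2)$. Hence, locally uniformly,
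$$r_\e=r'_\e+O(\e),\qquad r'_\e:=\eta^\delta*(\cL J_\e w-P_\e).$$
We estimate $r'_\e$ in two ways. First, $\cL J_\e w-P_\e=\cL(J_\e w-w)+R_\e$, so that
$$\|\chi r'_\e\|_{-2}=O(\e^{1/8}).$$
Secondly, we use the equation at the much smaller scale $\lambda=\delta^{16}$:
$$\cL J_\e w-P_\e=(J_\e P_\lambda-P_\e)+J_\e R_\lambda .$$
The first term is $\la1$ in $L^2_{\rm loc}$, by Lemma \ref{prod}(ii) with $\alpha+\beta$ close to $2$. For the second we use $\|\eta^\delta*f\|_0\le C\delta^{-2}\|f\|_{-2}$ and $\delta^{-2}\lambda^{1/8}=1$. Thus $\|\chi r'_\e\|_0\la1$. Interpolation gives $\|\chi r'_\e\|_{-s}\la\e^{s/16}$ for $0<s\le2$.
\end{proof}

\subsection{Energy Solutions}

From now on $(\Omega,\mathcal F,(\mathcal F_t),\mathbb P)$ satisfies the usual conditions, $W$ is a cylindrical $(\mathcal F_t)$-Wiener process on $L^2(\R)$, and $\xi=\partial_tW$. The filtration may be larger than that of $W$. Put
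$$Q_\e[h]=\tfrac12(\nabla_\e h)^2-\frac{\|\rho\|_{L^2}^2}{2\e}-\frac1{24},\qquad E_\e[h]=\cL h-Q_\e[h]-\xi .$$

\begin{definition}\label{energy}
An \emph{energy solution of order} $\gamma\in(0,\frac12]$ is an adapted field $h$ on $O$ such that, almost surely, $h$ is regular and $(E_\e[h])$ has order $\gamma$.
\end{definition}

A continuous adapted field $Y$ on $O$ is a \emph{weak solution of the stochastic heat equation} if
\begin{equation}\label{she}
\langle\cL Y,\psi\rangle=\iint\psi Y\,dW\quad\text{a.s., for every }\psi\in C_c^\infty(O).
\end{equation}

\begin{lemma}\label{split}
Let $h$ be regular. If $(E_\e[h])$ is a finite sum of families of orders $\gamma_i\ge\gamma>0$, then it has order $\gamma$.
\end{lemma}

\begin{proof}
Let $d_\e=\chi(E_\e[h]-E_{\e/2}[h])=\chi(Q_{\e/2}[h]-Q_\e[h])$. By regularity, $\|d_\e\|_0\la\e^{-1}$. So the part of $d_\e$ with $\langle\bk\rangle>1/\e$ is $\la\e^\gamma$ in $\|\cdot\|_{-1-\gamma}$. By assumption, the remaining part is $\la\sum_i\e^{\gamma-\gamma_i}\e^{\gamma_i}$ in the same norm. Since $E_\e[h]\to0$ in distributions, we have $\chi E_\e[h]=\sum_{\mu\le\e}d_\mu$, and the claim follows.
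\end{proof}

We use two groups of known results. Below, $p_t$ is the heat kernel of $\cL$.

\medskip
\noindent(K1) Call $m$ \emph{admissible} if it is an $\mathcal F_0$-measurable, nonzero, positive measure on $\R$ such that a.s.\ $\int e^{-a|x|}dm<\infty$ for some $a$. For such $m$ the stochastic heat equation has a mild solution $Z$, adapted to the filtration of $(m,W)$. It satisfies \eqref{she} and
$$\E[Z(t,x)^2\,|\,\mathcal F_0]\le C(p_t*m)(x)^2 .$$
Almost surely, $Z$ is strictly positive and regular on $O$, and $Z(t,x)dx\to m$ vaguely as $t\downarrow0$. See \cite{CD1,CD2,CK,AJRS}.

\medskip
\noindent(K2) Let $m=e^{B(x)}dx$, where $B$ is a two-sided Brownian motion, and let $H=\log Z$. For each $t$, $H(t,\cdot)-H(t,0)$ is a two-sided Brownian motion \cite{BG,FQ}. Stationary energy solutions with the time reversal property exist \cite{GJ,GJS}. By \cite{GP1}, the height function of such a solution, defined with the centered square, equals $H+t/24$, where $Z$ is driven by its martingale part. Hence $\langle E_\e[H],1_{[s,t]}\otimes\varphi\rangle\to0$ in probability. Moreover, the martingale inequality of \cite{GuJ} and \cite[Section 3]{GP1} applies to $u=\partial H$. For an element $G$ of the second chaos of spatial white noise, with kernel $\mathsf g$, and for $p\ge2$, it reads
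\begin{equation}\label{trick}
\Big\|\int_s^tG(u_r)dr\Big\|_{L^p(\Omega)}^2\le C_p(t-s)\iint\frac{|\hat{\mathsf g}(k_1,k_2)|^2}{k_1^2+k_2^2}\,dk_1dk_2 .
\end{equation}

\medskip
We call $H$ the \emph{reference solution}. For $\lambda<\e$, the kernel of $\int(Q_\e[H]-Q_\lambda[H])\varphi\,dx$ satisfies
$$|\hat{\mathsf g}(k_1,k_2)|^2\le C|\hat\varphi(k_1+k_2)|^2\min\big(1,\e^2(k_1^2+k_2^2)\big).$$
This also holds if the two squares use different mollifiers, so their limit does not depend on $\rho$. Since $\int\min(k^{-2},\e^2)dk=4\e$, inequality \eqref{trick} gives
\begin{equation}\label{ref}
\|\langle E_\e[H],1_{[s,t]}\otimes\varphi\rangle\|_{L^p(\Omega)}\le C_p\big(\e(t-s)\big)^{1/2}\|\varphi\|_{L^2}.
\end{equation}
By Lemma \ref{mom}, $H$ is an energy solution of order $1/2$.

\begin{theorem}\label{main}
For an adapted, almost surely regular field $h$ on $O$, the following are equivalent.

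(a) $h$ is an energy solution of some order $\gamma>1/8$.

(b) $e^h$ is a weak solution of the stochastic heat equation.

(c) $h$ is an energy solution of order $1/2$.
\end{theorem}

\begin{proof}
Adjoin an independent two-sided Brownian motion to $\mathcal F_0$; this affects none of the statements. Let $H=\log Z$ be the reference solution driven by $W$. Put $w=h-H$ and $g=(h+H)/2$. Then
\begin{equation}\label{diff}
E_\e[h]-E_\e[H]=\cL w-P_\e,\qquad P_\e=\nabla_\e g\,\nabla_\e w .
\end{equation}
For any regular $f$, Taylor's formula gives
\begin{equation}\label{jensen}
0\le\log J_\e e^f-J_\e f\la\e .
\end{equation}
Clearly (c) implies (a).

\medskip
\noindent[(a) implies (b)] By Lemma \ref{split} and \eqref{diff}, Proposition \ref{gen} applies almost surely. The fields $v_\e$ are smooth and adapted. Put $Z_\e=J_\e Z$ and $D_\e=\log Z_\e-J_\e H$. The ordinary product rule for a distribution and a smooth function gives
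\begin{equation}\label{ch}
\cL(Z_\e e^{v_\e})=e^{v_\e}\cL Z_\e+Z_\e e^{v_\e}r_\e-Z_\e e^{v_\e}\,\partial D_\e\,\partial v_\e .
\end{equation}
We test this identity with $\psi\in C_c^\infty(O)$. The left side tends to $\langle\cL e^h,\psi\rangle$. On the right there are three terms.

By Lemma \ref{test}, the first equals $\iint Z\,J_\e^*(\psi e^{v_\e})\,dW$. The integrand converges uniformly to $\psi e^h$, so the integral converges in probability to $\iint\psi e^h\,dW$.

The functions $\psi Z_\e e^{v_\e}$ are bounded in a H\"older norm, hence in $\|\cdot\|_s$ for some $s>0$. So the second term tends to zero by Proposition \ref{gen}.

The third term equals $\iint D_\e\,\partial(\psi Z_\e e^{v_\e}\partial v_\e)$. Here $|D_\e|\la\e$ by \eqref{jensen}. The other factor is $\la\e^{-1/2}$ in $L^1$, by Proposition \ref{gen} and the bound $|\partial Z_\e|\la\e^{-1/2}$. So this term also tends to zero, and (b) follows.

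\medskip
\noindent[(b) implies (c)] We proceed in three steps.

\textbf{Step 1.} We verify (A1)--(A3). Let $Y=e^h$. It\^o's formula gives
\begin{equation}\label{ito}
\cL\log J_\e Y=\frac12\Big(\frac{\nabla_\e Y}{J_\e Y}\Big)^2-\frac{\rho_\e^2*Y^2}{2(J_\e Y)^2}+J_\e\xi+n_\e[h],
\end{equation}
where
$$\langle n_\e[h],\psi\rangle=\iint\Big(\int\psi(t,x)\rho_\e(x-y)q_\e(t,x,y)\,dx\Big)W(dt,dy),\qquad q_\e=\frac{Y(t,y)}{J_\e Y(t,x)}-1 .$$
For nonsmooth $\rho$ one first mollifies $\rho$; every term in \eqref{ito} passes to the limit.

Fix $\alpha<1/2$. Since $|q_\e|\la\e^{1/2}$, truncating $q_\e$ at $\pm\e^\alpha$ almost surely changes nothing on a given compact set, once $\e$ is small. The truncated integrals satisfy the hypothesis of Lemma \ref{mom}, by It\^o's isometry. Hence $(n_\e[h])$ has order $1/2$.

For $f\in C(I)$ write $|f|$ for the supremum norm, and let
$$\ell_0(f)=\int f\rho\,dy,\qquad\ell_1(f)=\int f\,d\rho,\qquad\ell_2(f)=\int f\rho^2dy,$$
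where $d\rho$ is the distributional derivative of $\rho$. Define the smooth functionals
$$\Phi(f)=\frac{\ell_1(e^f)^2}{2\ell_0(e^f)^2}-\frac{\ell_1(f)^2}2,\qquad\Psi(f)=-\frac{\ell_2(e^{2f})}{2\ell_0(e^f)^2}.$$
Since $\ell_1(1)=0$, the Taylor series of $\Phi$ starts with a cubic term $\Phi_3$. This term and the linear term of $\Psi$ are
$$\Phi_3(f)=\tfrac12\ell_1(f)\ell_1(f^2)-\ell_1(f)^2\ell_0(f),\qquad\Psi_1(f)=\ell_2(1)\ell_0(f)-\ell_2(f).$$
At a point $(t,x)$, put $f(y)=h(t,x-\e y)-h(t,x)$, and define $F$ in the same way from $H$. The first two terms on the right of \eqref{ito} add up to
$$\tfrac12(\nabla_\e h)^2+\e^{-2}\Phi(f)+\e^{-1}\Psi(f).$$
Subtract the same identity for $Z$, and set $w^\e=\log J_\e Y-\log J_\e Z$. We obtain
\begin{equation}\label{weq}
\cL w^\e=P_\e+S_\e+n_\e[h]-n_\e[H],\qquad S_\e=\frac{\Phi(f)-\Phi(F)}{\e^2}+\frac{\Psi(f)-\Psi(F)}{\e}.
\end{equation}
Here $|f|+|F|\la\e^{1/2}$, and $\omega:=f-F$ has norm $\osc_\e w$. So (A3) holds, and (A2) follows from \eqref{jensen}. By Proposition \ref{reg}, $w\in F^\beta$ for all $\beta<3/2$.

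\textbf{Step 2.} We isolate the leading part of $S_\e$. Let $\iota(y)=y$ and write $\omega=-\e\nabla_\e w(t,x)\,\iota+\omega'$. Then
$$|\omega'|\le\e\int_I|\partial w(t,x-\e y)-\nabla_\e w(t,x)|\,dy .$$
Thus, in $L^2_{\rm loc}(O)$, $|\omega|$ is $O(\e)$ and $|\omega'|$ is $\la\e^{3/2}$. Put
$$\Theta_\e=\e^{-1}D\Phi_3(F)\iota+\Psi_1(\iota).$$
By Taylor's formula,
\begin{equation}\label{rem}
|S_\e+\Theta_\e\nabla_\e w|\la\e^{-1}|\omega'|+\e^{-1/2}|\omega|+\e^{-3/2}|\omega|^2 ,
\end{equation}
and the right side is $\la\e^{1/2}$ in $L^1_{\rm loc}(O)$.

We claim that $\E\Theta_\e=0$. By (K2), $\e^{-1/2}F$ is a two-sided Brownian motion $B$. Since $\ell_1(\iota)=-1$,
$$D\Phi_3(B)\iota=-\tfrac12\ell_1(B^2)+\ell_1(B)\ell_1(\iota B)+2\ell_1(B)\ell_0(B)-\ell_0(\iota)\ell_1(B)^2 .$$
Let $\sigma=\int\operatorname{sgn}(y)\rho(y)dy$. We have $\ell_1(B)=-\int\rho\,dB$, so $\E[\ell_1(B)B(y)]=-\int_0^y\rho$. Integration by parts gives
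\begin{align*}
\E\,\ell_1(B^2)&=-\sigma,&\E[\ell_1(B)\ell_1(\iota B)]&=\sigma/2+\ell_2(\iota),\\
\E[\ell_1(B)\ell_0(B)]&=-\sigma/2,&\E\,\ell_1(B)^2&=\ell_2(1).
\end{align*}
Therefore $\E\,D\Phi_3(B)\iota=\ell_2(\iota)-\ell_0(\iota)\ell_2(1)=-\Psi_1(\iota)$, as claimed.

\textbf{Step 3.} For fixed $t$, the field $\Theta_\e$ is centered and has bounded variance. Its values at points more than $\e|I|$ apart are independent. So the spatial Fourier transform of $\chi\Theta_\e$ has second moment $O(\e)$, uniformly in the frequency. By the Borel--Cantelli lemma, $\|\chi\Theta_\e\|_{(-1/2-\kappa)}\la\e^{1/2}$.

The space $H^{1/2+\kappa}(\R)$ is an algebra contained in $L^\infty$. By the Cauchy--Schwarz inequality in $\tau$,
$$\sup_t\|\psi(t,\cdot)\|_{H^{1/2+\kappa}}\le C\|\psi\|_{3/2+\kappa}.$$
Also $\|\chi\nabla_\e w\|_{(1/2+\kappa)}\la\e^{-\kappa}$ for small $\kappa$. By duality, these bounds and \eqref{rem} give $\|\chi S_\e\|_{-3/2-\kappa}\la\e^{1/2-\kappa}$. As $\kappa$ is arbitrarily small, $(S_\e)$ has order $1/2$.

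Finally, by \eqref{diff} and \eqref{weq},
$$E_\e[h]=E_\e[H]+S_\e+n_\e[h]-n_\e[H]+\cL(w-w^\e).$$
The last family has order $1$, because $\|\chi(w-w^\e)\|_0\la\e$. The others have order $1/2$. Lemma \ref{split} gives (c).\end{proof}

\section{Uniqueness and Martingale Representation}

\subsection{General Initial Data}

We say that $h$ has \emph{initial measure} $m$ if, almost surely, $e^{h(t,x)}dx\to m$ vaguely as $t\downarrow0$ and
\begin{equation}\label{growth}
\int_0^T\!\!\int e^{2h(t,x)-a|x|}\,dx\,dt<\infty\quad\text{for some }a .
\end{equation}
The constant $a$ may be random. No moment condition is imposed.

\begin{theorem}\label{ivp}
Let $m$ be admissible and $\gamma\in(\frac18,\frac12]$. There is exactly one energy solution of order $\gamma$ with initial measure $m$. It is $\log Z$, with $Z$ as in (K1).
\end{theorem}

\begin{proof}
[Existence] By (K1) and Theorem \ref{main}, $\log Z$ has order $1/2$, and by Lemma \ref{split} it has order $\gamma$. Condition \eqref{growth} follows from (K1) and
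$$\int(p_t*m)^2e^{-2a|x|}dx\le Ct^{-1/2}\Big(\int e^{-a|x|}dm\Big)^2 .$$

[Uniqueness] Let $h$ be another solution and put $D=e^h-Z$. By Theorem \ref{main} and \eqref{growth}, for $\varphi\in C_c^\infty(\R)$,
$$D_t(\varphi)=\tfrac12\int_0^tD_s(\varphi'')ds+\int_0^t\!\!\int\varphi D\,dW .$$
Let $\tau_n$ be the first time at which $\int_0^t\int D^2e^{-n|x|}$ exceeds $n$, or $T$ if there is none. Almost surely $\tau_n=T$ for large $n$. Put
$$\tilde D(t,x)=\int_0^t\!\!\int p_{t-s}(x-y)1_{\{s\le\tau_n\}}D(s,y)\,W(ds,dy).$$
Before time $\tau_n$, the function $D-\tilde D$ solves the heat equation with zero initial data, and it lies in $L^2(e^{-n|x|}dt\,dx)$. Hence it vanishes there. By It\^o's isometry, the integrable function $y(t)=\E[1_{\{t<\tau_n\}}\int D(t,x)^2e^{-n|x|}dx]$ therefore satisfies
$$y(t)\le C_n\int_0^t(t-s)^{-1/2}y(s)ds .$$
Gronwall's lemma gives $y=0$.
\end{proof}

Let $(e_i)\subset C_c^\infty(\R)$ be an orthonormal basis of $L^2(\R)$. The \emph{coordinate martingales} $M^i=W(e_i)$ are the martingale parts of the coordinates $h_t(e_i)$.

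\begin{corollary}\label{rep}
Let $h$ be as in Theorem \ref{ivp}. The completed filtrations of $h$ and of $(m,W)$ coincide at positive times. Every square integrable functional $G$ of $h$ has the form
$$G=\E[G\,|\,m]+\sum_i\int_0^T\phi^i_s\,dM^i_s,$$
with predictable processes $\phi^i$ such that $\E\sum_i\int_0^T|\phi_s^i|^2ds\le\E G^2$.
\end{corollary}

\begin{proof}
The field $h$ is adapted to $(m,W)$ by Theorem \ref{ivp}. Conversely, $m=\lim_{t\downarrow0}e^{h_t}dx$ and $\xi=\cL h-\lim_\e Q_\e[h]$. Now apply It\^o's representation theorem to $W$.
\end{proof}

\subsection{Stationary Energy Solutions}

We recall the definition of \cite{GJ} in our normalization, keeping only the conditions that we need. It concerns the Burgers field $u=\partial h$. In this subsection $\e$ and $\delta$ need not be dyadic.

\begin{definition}\label{gjdef}
Let $u$ be an adapted process with paths in $C([0,T];\mathcal S'(\R))$, such that each $u_t$ is a standard white noise. Put
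$$\mathcal A^\e_t(\varphi)=\int_0^t\!\!\int\big((J_\e u_r)^2-\e^{-1}\|\rho\|_{L^2}^2\big)\varphi\,dx\,dr ,\qquad\mathcal A^\e_{s,t}=\mathcal A_t^\e-\mathcal A_s^\e .$$
Then $u$ is a \emph{stationary energy solution} if there is a constant $C$ such that the following hold for all $f\in C_c^\infty(\R)$.

(i) $\E|\mathcal A^\e_{s,t}(f')-\mathcal A^\delta_{s,t}(f')|^2\le C\e(t-s)\|f'\|_{L^2}^2$ whenever $0<\delta<\e<1$ and $s<t$.

(ii) With $\mathcal A=\lim_\e\mathcal A^\e$, the process
$$M_t(f)=u_t(f)-u_0(f)-\tfrac12\int_0^tu_r(f'')dr+\tfrac12\mathcal A_t(f')$$
is a continuous martingale with quadratic variation $t\|f'\|_{L^2}^2$.
\end{definition}

\begin{theorem}\label{stat}
Let $u$ be a stationary energy solution, and let $h_0$ be the primitive of $u_0$ that vanishes at the origin. Then $W(f')=-M(f)$ defines a cylindrical Wiener process, and $u=\partial\log Z$, where $Z$ is the mild solution driven by $W$ with $Z_0=e^{h_0}$. In particular, stationary energy solutions are unique pathwise and in law, and they have the time reversal property required in \cite{GuJ,GP1}.
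\end{theorem}

\begin{proof}
\textbf{Step 1.} We construct the height function. Derivatives of test functions are dense in $L^2(\R)$. So $W$ extends by isometry to $L^2(\R)$, and it is a cylindrical Wiener process by L\'evy's theorem. A Gaussian computation at fixed time gives
$$\|\mathcal A^\e_{s,t}(\varphi)\|_{L^2(\Omega)}\le C(t-s)\e^{-1/2}\|\varphi\|_{L^2}.$$
Hence (i) extends from $f'$ to every $\varphi\in L^2(\R)$, and $\mathcal A(\varphi)$ is defined. Choosing $\e=(t-s)^{1/2}$ for small $t-s$, we get
\begin{equation}\label{34}
\|\mathcal A_{s,t}(\varphi)\|_{L^2(\Omega)}\le C(t-s)^{3/4}\|\varphi\|_{L^2}.
\end{equation}
Define
$$h_t(\varphi)=h_0(\varphi)-\tfrac12\int_0^tu_r(\varphi')dr+\tfrac12\mathcal A_t(\varphi)+W_t(\varphi)-\frac t{24}\int\varphi\,dx .$$
Let $\chi\in C_c^\infty(\R)$. Take $\varphi=\chi e^{-ikx}$ and integrate the second moments of the increments against $(1+k^2)^{-2}dk$. Kolmogorov's criterion, with \eqref{34} for $\mathcal A$ and Gaussian moments for $W$, gives a version with
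\begin{equation}\label{hol}
\chi h\in C^{1/5}([0,T];H^{-2}(\R)).
\end{equation}
By (ii), $\partial h=u$. Moreover, $E_\e[h]=\frac12\partial_t(\mathcal A-\mathcal A^\e)$, which has order $1/2$ by (i) and Lemma \ref{mom}.

\textbf{Step 2.} We show that $h$ is regular. Fix a test function $\varphi_0$ of integral one, and $\alpha<1/2$. For each $t$, $h_t-h_t(\varphi_0)$ is a Brownian motion minus its $\varphi_0$-average. Its local $C^\alpha$ norm therefore has moments of all orders, independent of $t$. Since $h_t(\varphi_0)$ is bounded in $t$, the Borel--Cantelli lemma gives
$$\max\big\{\|\chi h_t\|_{C^\alpha}:t\in\lambda^{15}\mathbb Z\cap[0,T]\big\}=O(\lambda^{-\kappa})\qquad\text{for all }\kappa>0 .$$
Let $\Pi_\lambda$ be a smooth Littlewood--Paley block at spatial frequency $1/\lambda$. By \eqref{hol},
\begin{equation}\label{blk}
\|\Pi_\lambda(\chi h_t-\chi h_s)\|_\infty\le C\lambda^{-5/2}|t-s|^{1/5}.
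\end{equation}
Comparing $t$ with the nearest grid point, we obtain
$$\sup_t\|\Pi_\lambda(\chi h_t)\|_\infty\le C(\lambda^{\alpha-\kappa}+\lambda^{1/2}).$$
This is the required H\"older continuity in $x$. Interpolating it with \eqref{blk} gives H\"older continuity in $t$.

Finally, $\E\int_0^T\int e^{2(h(t,x)-h(t,0))-3|x|}dx\,dt<\infty$ and $h(\cdot,0)$ is bounded, so \eqref{growth} holds. Theorem \ref{ivp} gives $h=\log Z$. Thus $u$ has the law of the process in (K2), which has the time reversal property.
\end{proof}

\section{Examples}

\begin{example}
Theorem \ref{ivp} applies to $m=e^{h_0}dx$ for every continuous $h_0$ of at most linear growth, in particular to flat data. It also applies to $m=\delta_0$. So the narrow wedge solution is the only energy solution of order greater than $1/8$ with initial measure $\delta_0$.
\end{example}

Our second example shows that the threshold cannot be lowered.

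\begin{theorem}\label{sharp}
On a suitable probability space carrying the reference solution $H$, there is an adapted field $w$, supported in a nonrandom compact subset of $O$ and nonzero with positive probability, such that $H+w$ is an energy solution of order $1/8$. The solutions $H$ and $H+w$ have the same initial measure and the same noise, but different laws.
\end{theorem}

We work in the parabolic H\"older--Besov spaces $\cC^s$, and write $\tau_z$ for translation by $z$ in $x$. The following facts are standard \cite{BCD,H2}. For $0<s<s'$, $r\in\R$ and $0\le e\le1$,
\begin{gather}
\|fg\|_{\cC^{-s}}\le C\|f\|_{\cC^{-s}}\|g\|_{\cC^{s'}},\qquad\|\eta^\mu*f\|_\infty\le C\mu^{-s}\|f\|_{\cC^{-s}},\label{b1}\\
\|\tau_zf-f\|_{\cC^{r-e}}\le C|z|^e\|f\|_{\cC^r},\qquad\|\eta^\mu*f-f\|_{\cC^{r-e}}\le C\mu^e\|f\|_{\cC^r}.\label{b2}
\end{gather}
For $f$ supported in a fixed compact set, $\|f\|_{-s'}\le C\|f\|_{\cC^{-s}}$. We also use Kolmogorov's criterion in the following form. Suppose that a random distribution $f$, tested against $L^1$-normalized test functions of parabolic scale $\nu\le1$, has $L^p(\Omega)$ norm at most $C_pA\nu^{-s}$ for every $p$. Then $\E\|\chi f\|_{\cC^{-s'}}\le CA$.

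\begin{proof}[Proof of Theorem \ref{sharp}]
The critical case of \eqref{boot} is $\theta=1/4$, $a=2$. Accordingly, we cancel the error at scale $\mu_j=2^{-j}$ by a perturbation at scale $\lambda_j=\mu_j^3$. For sequences indexed by $j$, the symbol $\la$ allows a factor $\lambda_j^{-\kappa}$.

\textbf{Step 1.} We decompose $H$. Extend $\xi$ to a white noise on $\R^2$ whose restriction to negative times is $\mathcal F_0$-measurable. Let $K$ be the heat kernel multiplied by a smooth compactly supported function equal to one on $[-2,2]^2$. Put $X=K*\xi$ and $V=H-X$. Then $\cL X-\xi$ is smooth.

Let $\psi$ be a test function of scale $\nu$, supported in $[t_0,t_0+\nu^2]\times\R$. We have $\cL H-\xi=Q_\nu[H]+E_\nu[H]$. The first term is $O(\nu^{-1})$ in $L^p(\Omega)$ at each point. For the second,
$$\langle E_\nu[H],\psi\rangle=-\int_{t_0}^{t_0+\nu^2}\langle E_\nu[H],1_{[t_0,t]}\otimes\partial_t\psi(t,\cdot)\rangle\,dt ,$$
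which is $O(\nu^{-1})$ in $L^p(\Omega)$ by \eqref{ref}. By Kolmogorov's criterion and the interior Schauder estimate, $V\in\cC^{1-\kappa}_{\rm loc}(O)$ for all $\kappa>0$. In particular, $H\in\cC^{1/2-\kappa}_{\rm loc}(O)$.

Choose $\phi\in C_c^\infty((0,1)\times(-1,1))$ such that the bounded Lipschitz function
$$c(y)=\iint\partial p_t(x-y)\,\partial\phi(t,x)\,dt\,dx$$
satisfies $c(0)=1$. Put $\zeta_j=\phi(\cdot/\lambda_j^2,\cdot/\lambda_j)*\xi$. These fields are smooth, Gaussian and adapted. By scaling,
$$\E[\tau_z\partial X\,\partial\zeta_j]=c(z/\lambda_j)\qquad\text{for }|z|\le1 .$$
By the Gaussian tail bound, almost surely on compact sets,
\begin{equation}\label{zeta}
|\partial_t^l\partial^n\zeta_j|\le C\sqrt j\,\lambda_j^{3/2-2l-n}.
\end{equation}

\textbf{Step 2.} We define the iteration. Fix a nonzero $w^*\in C_c^\infty(O)$ and a large integer $j_0$. Let $\Lambda_j:\R\to\R$ be truncation at the levels $\pm L_j$, where $L_j=2^{\sqrt j}\mu_j^{-3/4}$. Start from $w_{j_0}=w^*$ and $A_{j_0}=0$. Given $w_j$ and $A_j$, define
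\begin{align*}
F_j&=\cL w_j-\partial H\,\partial w_j-\tfrac12(\partial w_j)^2+A_j,\\
A_{j+1}&=\eta^{\mu_{j+1}}*\Lambda_{j+1}(\eta^{\mu_{j+1}}*F_j),\qquad a_{j+1}=A_{j+1}-A_j,\\
w_{j+1}&=w_j+\theta_{j+1},\qquad\theta_{j+1}=a_{j+1}\zeta_{j+1}.
\end{align*}
Every $w_j$ is smooth and adapted. The supports grow by $O(\mu_j)$ at step $j$, so for large $j_0$ they stay in a fixed compact subset of $O$. The truncation gives
\begin{equation}\label{amp}
|\partial_t^l\partial^na_j|\le CL_j\mu_j^{-2l-n}
\end{equation}
with nonrandom constants. Together with \eqref{zeta}, this yields
\begin{equation}\label{theta}
|\partial_t^l\partial^n\theta_j|\le C\sqrt j\,2^{\sqrt j}\lambda_j^{5/4-2l-n}.
\end{equation}
Hence $w=\lim w_j$ exists in $\cC^{5/4-\kappa}$ for all $\kappa>0$. The same Gaussian bound shows that $\sum_{j>j_0}\E\|\theta_j\|_\infty\to0$ as $j_0\to\infty$. So $w\ne0$ with positive probability if $j_0$ is large.

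\textbf{Step 3.} We show that $\partial H\,\partial\theta_j$ is close to $a_j$. For $|z|\le1$, write
\begin{gather*}
\tau_z\partial H\,\partial\theta_j=c(z/\lambda_j)a_j+N_j^z,\\
N_j^z=a_j\Gamma_j^z+(\tau_z\partial V)\,a_j\partial\zeta_j+(\tau_z\partial H)\,\zeta_j\partial a_j ,
\end{gather*}
where $\Gamma_j^z$ is the Wick product of $\tau_z\partial X$ and $\partial\zeta_j$. We estimate $N_j^0$ and $N_j^z-N_j^0$ together. In the first case we take $e=0$ and read $|z|^e$ as $1$. In the second case we take $e=1/8$.

Put $|\bk|=|\tau|^{1/2}+|k|$. The spectral density of $\partial X$, respectively of $(\tau_z-1)\partial X$, is at most $C|z|^{2e}|\bk|^{2e-2}$. That of $\partial\zeta_j$ is a constant times
$$\lambda_j^6k^2|\hat\phi(\lambda_j^2\tau,\lambda_jk)|^2\le C\lambda_j^{4/3-2e}|\bk|^{-8/3-2e}.$$
Both singularities are integrable in parabolic dimension $3$. The spectral density of a Wick product is bounded by a constant times the convolution of the two densities. Here this is at most $C|z|^{2e}\lambda_j^{4/3-2e}|\bk|^{-5/3}$.

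By hypercontractivity, the Wick product tested at scale $\nu$ therefore has $L^p(\Omega)$ norm at most $C_p|z|^e\lambda_j^{2/3-e}\nu^{-2/3}$. By \eqref{amp}, $\|a_j\|_{\cC^{s'}}\la\lambda_j^{-1/4-s'/3}$, and we note that $\frac23-\frac14-\frac29=\frac7{36}>\frac2{11}$. Fix $s\in(\frac23,\frac34)$ sufficiently close to $\frac23$. Kolmogorov's criterion and \eqref{b1} bound the expected $\cC^{-s}$ norm of $a_j\Gamma_j^0$, respectively of $a_j(\Gamma^z_j-\Gamma^0_j)$, by
\begin{equation}\label{res}
C|z|^e\lambda_j^{2/11-e}.
\end{equation}

The other two terms of $N_j$ satisfy \eqref{res} pathwise, uniformly in $z$. To see this, apply \eqref{b1} and \eqref{b2} with
$$\|a_j\partial\zeta_j\|_{\cC^{e+\kappa}}\la\lambda_j^{1/4-e-\kappa},\qquad
\|\zeta_j\partial a_j\|_{\cC^{1/2+e+\kappa}}\la\lambda_j^{5/12-e-\kappa},$$
and observe that $1/2+e<s$.

Averaging over translations gives $\nabla_\e H\,\nabla_\e\theta_j=a_{j,\e}+N_{j,\e}$, where
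\begin{align*}
a_{j,\e}&=\iint\rho_\e(y)\rho_\e(y')\,c\big((y'-y)/\lambda_j\big)\,\tau_ya_j\,dy\,dy',\\
N_{j,\e}&=\iint\rho_\e(y)\rho_\e(y')\,\tau_yN_j^{y'-y}\,dy\,dy' .
\end{align*}
From \eqref{res}, \eqref{b2} and the Borel--Cantelli lemma we conclude that, almost surely,
\begin{equation}\label{N}
\|N_j^0\|_{\cC^{-s}}=O(\lambda_j^{1/6}),\qquad\sum_j\|N_{j,\e}-N^0_j\|_{\cC^{-1}}\la\e^{1/8}.
\end{equation}

\textbf{Step 4.} We show that the truncation is eventually inactive. Since $c(0)=1$,
\begin{equation}\label{F}
F_j=\cL w_j-\tfrac12(\partial w_j)^2-\partial H\,\partial w^*-\sum_{j_0<i\le j}N_i^0 .
\end{equation}
All terms except $\cL(w_j-w^*)$ are bounded in $\cC^{-s}$, uniformly in $j$. For that term, we let $\cL$ act either on $\theta_i$ or on the mollifier. By \eqref{theta},
$$\sum_i\|\eta^{\mu_j}*\cL\theta_i\|_\infty\le C\sum_i\sqrt i\,2^{\sqrt i}\min\big(\lambda_i^{-3/4},\mu_j^{-2}\lambda_i^{5/4}\big)\le C\sqrt j\,2^{\sqrt{j/3}}\mu_j^{-3/4},$$
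because the terms decay geometrically away from $i=j/3$. Hence $\|\eta^{\mu_j}*F_{j-1}\|_\infty=o(L_j)$. So, almost surely, $A_j=\eta^{\mu_j}*\eta^{\mu_j}*F_{j-1}$ for all large $j$.

By \eqref{theta}, \eqref{N} and \eqref{F}, the sequence $(F_j)$ is bounded in $\cC^{-3/4-\kappa}$, and it has a limit $F$ with $\|F-F_j\|_{\cC^{-1}}=O(\lambda_j^{1/6})$. Now \eqref{b2} gives
$$\|F-A_j\|_{\cC^{-9/8}}\la\mu_j^{3/8}=\lambda_j^{1/8}.$$
Therefore
\begin{equation}\label{sum}
F=\sum_ja_j,\qquad\|a_j\|_{\cC^{-9/8}}\la\lambda_j^{1/8}.
\end{equation}

\textbf{Step 5.} We compute the order. By \eqref{F} and \eqref{sum},
\begin{align*}
E_\e[H+w]-E_\e[H]={}&\sum_j(a_j-a_{j,\e})+\sum_j(N_j^0-N_{j,\e})\\
&+\tfrac12\big((\partial w)^2-(\nabla_\e w)^2\big)+\big(\partial H\,\partial w^*-\nabla_\e H\,\nabla_\e w^*\big).
\end{align*}
The second line is $\la\e^{1/4}$ in $\cC^{-1}$, and the second sum is controlled by \eqref{N}. In the first sum we use \eqref{sum}, the Lipschitz continuity of $c$, and the bound $|\partial a_j|\le C\lambda_j^{-2/3}$. For every small $\kappa$, its $\cC^{-9/8}$ norm is at most
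$$C\sum_{\lambda_j\le\e}\lambda_j^{1/8-\kappa}+C\e\sum_{\lambda_j>\e}\big(\lambda_j^{-7/8-\kappa}+\lambda_j^{-2/3}\big)\le C\e^{1/8-\kappa}.$$
By Lemma \ref{split}, $H+w$ has order $1/8$.

For both solutions, the initial measure and the noise are recovered from the field by the same measurable map, as in Corollary \ref{rep}. If their laws were equal, $H+w$ would be the Cole--Hopf solution determined by these data. This would force $w=0$ almost surely.
\end{proof}

\appendix
\section{Appendix: Two Stochastic Lemmas}

\begin{lemma}\label{mom}
Let $\chi(t,x)=\chi_1(t)\chi_2(x)$ be a cutoff, and let $N^\e$ be continuous processes with values in the distributions on $\R$. Suppose that
$$\E|N_t^\e(\varphi)-N_s^\e(\varphi)|^2\le C\e^{2\alpha}|t-s|\,\|\varphi\|_{L^2}^2$$
for $s,t$ in an interval containing the support of $\chi_1$, and for test functions $\varphi$ supported in the support of $\chi_2$. Then almost surely $\|\chi\,\partial_tN^\e\|_{-3/2-\kappa}\la\e^\alpha$ for every $\kappa>0$.
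\end{lemma}

Cutoffs of product form suffice in Definition \ref{def}, since every cutoff is a smooth multiple of one.

\begin{proof}
Subtracting a fixed value, we may assume that $N^\e$ vanishes at one point of the time interval. Let $n_k(t)=N_t^\e(\chi_2e^{-ikx})$ and $f_k=\chi_1n_k$. By Plancherel's theorem, for $R\ge1$,
$$\E\int_{|\tau|\le R^2}\tau^2|\hat f_k(\tau)|^2d\tau\le CR^4\,\E\|f_k(\cdot+R^{-2})-f_k\|_{L^2}^2\le C\e^{2\alpha}R^2 ,$$
uniformly in $k$. Since $\chi_1\partial_tn_k=\partial_tf_k-\chi_1'n_k$, integration over $|k|\le R$ gives
$$\E\int_{\langle\bk\rangle\le R}|\widehat{\chi\,\partial_tN^\e}|^2d\bk\le C\e^{2\alpha}R^3 .$$
Summing over dyadic $R$, we get $\E\|\chi\,\partial_tN^\e\|^2_{-3/2-\kappa}\le C\e^{2\alpha}$. The Borel--Cantelli lemma along dyadic $\e$ completes the proof.
\end{proof}

\begin{lemma}\label{test}
If $Y$ is a weak solution of the stochastic heat equation, then \eqref{she} also holds for every smooth adapted field $\psi$ supported in a nonrandom compact subset of $O$.
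\end{lemma}

\begin{proof}
Let $\sigma_\nu$ be a smooth, even, compactly supported approximation of the identity in $x$. By \eqref{she}, for each $x$ the process $Y^\nu(t,x)=\sigma_\nu*Y(t,x)$ is a semimartingale on compact subintervals of $(0,T)$, with
$$dY^\nu(t,x)=\tfrac12\partial^2Y^\nu(t,x)\,dt+\int\sigma_\nu(x-y)Y(t,y)\,W(dt,dy).$$
The process $\psi(\cdot,x)$ has finite variation. Apply the product rule, and integrate in $x$ by the stochastic Fubini theorem, after stopping. This gives
$$\langle\cL Y^\nu,\psi\rangle=\iint(\sigma_\nu*\psi)Y\,dW .$$
As $\nu\to0$, both sides converge in probability to the corresponding sides of \eqref{she}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Sepp\"al\"ainen, The Green's function of the parabolic Anderson model and the continuum directed polymer, arXiv:2208.11255.
\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
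\bibitem{BPS} V. Bally, E. Pardoux, L. Stoica, Backward stochastic differential equations associated to a symmetric Markov process, \emph{Potential Anal.} 22 (2005).
\bibitem{BG} L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{CD2} L. Chen, R. C. Dalang, H\"older-continuity for the nonlinear stochastic heat equation with rough initial conditions, \emph{Stoch. PDE Anal. Comput.} 2 (2014).
\bibitem{CD1} L. Chen, R. C. Dalang, Moments and growth indices for the nonlinear stochastic heat equation with rough initial conditions, \emph{Ann. Probab.} 43 (2015).
\bibitem{CK} L. Chen, K. Kim, On comparison principle and strict positivity of solutions to the nonlinear stochastic fractional heat equations, \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 53 (2017).
\bibitem{CET} P. Constantin, W. E, E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).
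\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi, Dissipative continuous Euler flows, \emph{Invent. Math.} 193 (2013).
\bibitem{GJ} P. Gon\c calves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem{GJS} P. Gon\c calves, M. Jara, M. Simon, Second order Boltzmann--Gibbs principle for polynomial functions and applications, \emph{J. Stat. Phys.} 166 (2017).
\bibitem{GPP} L. Gr\"afner, N. Perkowski, S. Popat, Energy solutions of singular SPDEs on Hilbert spaces with applications to domains with boundary conditions, preprint, 2024.
\bibitem{GIP} M. Gubinelli, P. Imkeller, N. Perkowski, Paracontrolled distributions and singular PDEs, \emph{Forum Math. Pi} 3 (2015).
\bibitem{GuJ} M. Gubinelli, M. Jara, Regularization by noise and stochastic Burgers equations, \emph{Stoch. PDE Anal. Comput.} 1 (2013).
\bibitem{GP1} M. Gubinelli, N. Perkowski, Energy solutions of KPZ are unique, \emph{J. Amer. Math. Soc.} 31 (2018).
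\bibitem{GP2} M. Gubinelli, N. Perkowski, Probabilistic approach to the stochastic Burgers equation, in \emph{Stochastic Partial Differential Equations and Related Fields}, Springer, 2018.
\bibitem{GP3} M. Gubinelli, N. Perkowski, The infinitesimal generator of the stochastic Burgers equation, \emph{Probab. Theory Related Fields} 178 (2020).
\bibitem{H1} M. Hairer, Solving the KPZ equation, \emph{Ann. of Math.} 178 (2013).
\bibitem{H2} M. Hairer, A theory of regularity structures, \emph{Invent. Math.} 198 (2014).
\bibitem{HZZ} M. Hofmanov\'a, R. Zhu, X. Zhu, A class of supercritical/critical singular stochastic PDEs: existence, non-uniqueness, non-Gaussianity, non-unique ergodicity, \emph{J. Funct. Anal.} 285 (2023).
\bibitem{KP} H. Kremp, N. Perkowski, Rough weak solutions for singular L\'evy SDEs, preprint, 2023.
\bibitem{N} H. Nagoji, Maximal dissipativity for the Dirichlet operator associated to the dynamical $\Phi^4$ model on the plane, arXiv:2611.19677.
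\bibitem{PR} N. Perkowski, T. C. Rosati, The KPZ equation on the real line, \emph{Electron. J. Probab.} 24 (2019).
\bibitem{Y} K. Yang, Hairer--Quastel universality in non-stationarity via energy solution theory, \emph{Electron. J. Probab.} 28 (2023).
\bibitem{Z} R.-C. Zhu, BSDE and generalized Dirichlet forms: the infinite dimensional case, \emph{Forum Math.} 27 (2015). Numbering as in the arXiv version.
\end{thebibliography}

\end{document}
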